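\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\grad}{\mathbf{grad}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{\mathbf{curl}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\boldsymbol{E}}
\newcommand{\F}{\boldsymbol{F}}
\newcommand{\W}{\boldsymbol{W}}
\newcommand{\X}{\boldsymbol{X}}
\newcommand{\K}{\underline{\boldsymbol{K}}}
\newcommand{\B}{\boldsymbol{B}_0}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\ww}{\boldsymbol{w}}
\newcommand{\tht}{\boldsymbol{\theta}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{lmm}[thrm]{Lemma}
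\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{hpthss}{Hypothesis}
\theoremstyle{definition}
\newtheorem{dfntn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}

\begin{document}
\title[Resonant heating in three-dimensional plasmas]{Resonant heating in three-dimensional magnetised plasmas: limiting absorption and radiation condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-harmonic Maxwell equations in a bounded, three-dimensional, cold magnetised plasma with no symmetry, as absorption tends to zero. The limit system changes type across the cut-off and hybrid resonance surfaces, which are assumed not to meet the wall. We prove a limiting absorption principle when no resonance ray has a bounded wave number and the frequency avoids a discrete set. These two conditions are also necessary for the underlying uniform estimates. The limit is independent of the absorption mechanism and is singled out by a radiation condition. The absorbed power converges, and its limit is zero exactly when the lossless problem has a solution of finite energy. For lower hybrid waves, in any magnetic geometry and under an explicit steepness condition on the density, the limit power is positive for all antenna currents outside a closed subspace of infinite codimension.

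\smallskip\noindent\textsc{R\'esum\'e.}
Nous \'etablissons un principe d'absorption limite pour un plasma froid magn\'etis\'e tridimensionnel, sous une condition de non-capture qui est aussi n\'ecessaire aux estimations uniformes. La limite ne d\'epend pas du m\'ecanisme d'absorption. Pour l'onde hybride basse et un profil de densit\'e assez raide, le chauffage limite est strictement positif pour un courant d'antenne g\'en\'erique.
\end{abstract}
\maketitle

\section{Introduction}

Radio-frequency waves are a standard way of delivering energy to a magnetically confined plasma~\cite{Stix}. Their simplest realistic description is the cold plasma model: the time-harmonic Maxwell equations with an anisotropic, inhomogeneous dielectric tensor. Collisions and Landau damping give this tensor a positive imaginary part, and Back, Hattori, Labrunie, Roche and Bertrand~\cite{BHLRB} showed that the boundary value problem is then well-posed. Their bounds degenerate as absorption tends to zero, which is the regime of fusion plasmas. They expected the lossless problem to be ill-posed and the heating to persist in the limit.

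\medbreak

This expectation has been confirmed for reduced models. Despr\'es, Imbert-G\'erard and Weder~\cite{DIW} constructed the limit solution and computed the heating in slab geometry. Formulations of the limit problem in one and two dimensions were proposed in~\cite{CPD,NCDC,CKP}. Recently, Kachanovska and Peillon~\cite{KP} proved a limiting absorption principle, with a radiation condition, for the scalar equation governing propagation in a plane orthogonal to the magnetic field. That equation is elliptic except on a curve, on which the singularity is known in advance to lie.

\medbreak

In three dimensions the picture is different. The electrostatic part of the field obeys an equation which is hyperbolic in a whole region, bounded by the cut-off and hybrid resonance surfaces. As the magnetic flux through a closed surface vanishes, there are always points where the magnetic field is tangent to these surfaces. Singularities at tangency points were predicted by Piliya and Fedorov~\cite{PF}, and two-dimensional scalar models of mixed type were studied in~\cite{MSW,Otway}. We know of no earlier limiting absorption principle for the three-dimensional system without symmetry.

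\medbreak

We prove one here (Theorem~\ref{thm-lap}). Its geometric assumption is that the wave number is unbounded along every electrostatic ray. Outside a discrete set of frequencies, the field and the absorbed power then converge at an explicit rate. Their limits are the same for all absorption mechanisms, and the heat is deposited on the attractor of the rays. The assumption is necessary for the uniform estimates behind this result (Theorem~\ref{thm-nec}). We also prove that an antenna on the wall does heat the plasma in the limit (Theorem~\ref{thm-heat}), in which case the lossless variational problem has no solution. For lower hybrid waves, the geometric assumptions follow from one pointwise inequality, which holds in any magnetic configuration if the density profile is steep enough (Corollary~\ref{cor-lh}). Our coefficients are smooth, cyclotron layers are excluded, and the resonant zone must not touch the wall. Unlike~\cite{DIW,KP}, we do not compute the profile of the singularity.

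\medbreak

In \S\ref{sec-model} we set up the model and the rays, and give the criterion for lower hybrid waves. Uniform estimates are derived in \S\ref{sec-est}. There we borrow from the theory of forced internal waves: escape functions and their attractors from Colin de Verdi\`ere and Saint-Raymond~\cite{CSR,CdV}, and radial estimates from Dyatlov and Zworski~\cite{DZ}, after Melrose~\cite{Mel} and Vasy~\cite{Vasy}. The papers \cite{CSR,CdV,DZ} treat scalar operators of order zero on closed manifolds, with a complex frequency as absorption. We need versions for the Maxwell system with mixed boundary conditions and arbitrary passive perturbations.

\smallbreak

The passage to the limit occupies \S\ref{sec-lim}. In \S\ref{sec-heat} we use wave packets to prove the necessity statement, and to show that the resonant zone can be excited from the wall.

\section{Vanishing absorption: model problem}
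\label{sec-model}

\subsection{The wave equation}
Let $\Omega\subset\mathbb R^3$ be a bounded connected Lipschitz domain. Its boundary $\Gamma$ consists of the antenna $\Gamma_A\neq\emptyset$ and a perfect conductor $\Gamma_C$, both relatively open and separated by a Lipschitz interface. Let $\B$ be the static magnetic field and $\bb=\B/|\B|$. The species $\varsigma$ has plasma frequency $\omega_{p\varsigma}(x)$ and signed cyclotron frequency $\omega_{c\varsigma}(x)$. The lossless dielectric tensor at the frequency $\omega>0$ is the Hermitian matrix given by
\[
\K_0\E=S\,\E_\perp+P\,(\bb\cdot\E)\,\bb+\ii D\,\bb\times\E,
\]
where $\perp$ denotes the part orthogonal to $\bb$, and
\begin{equation}\label{stix}
S\pm D=1-\sum_\varsigma\frac{\omega_{p\varsigma}^2}{\omega(\omega\pm\omega_{c\varsigma})},\qquad
P=1-\sum_\varsigma\frac{\omega_{p\varsigma}^2}{\omega^2}.
\end{equation}
Its eigenvalues are $S\pm D$ and $P$, and its eigenvectors do not depend on $\omega$. We choose the unit of length so that $\omega/c=1$. The following assumption is always in force.

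\begin{hpthss}\label{hyp-1}
The field $\B$ and the densities are smooth and do not vanish on $\overline\Omega$, and $\omega\ne|\omega_{c\varsigma}|$ there. The matrix $\K_0$ is positive definite on $\Gamma$.
\end{hpthss}

The last condition holds if the plasma is tenuous enough at the wall.

\begin{dfntn}
An \emph{absorbing sequence} is a sequence of matrix fields $\K_j$, $j\ge1$, such that $\K_j\to\K_0$ in $C^\infty(\overline\Omega)$ and each $\Im\K_j:=(\K_j-\K_j^*)/2\ii$ is positive definite on $\overline\Omega$.
\end{dfntn}

By \cite[\S4.1]{BHLRB}, the tensors of that paper form such a sequence whenever the collision frequency $\nu_c>0$ and the Landau coefficient $\gamma_e\ge0$ tend to zero in $C^\infty(\overline\Omega)$, at any relative speed. Another example is $\K_0+\ii\nu_j$, with constants $\nu_j\downarrow0$.

\medbreak

Let $\V$ be the closure in $\mathbf H(\curl;\Omega)$ of the smooth fields vanishing near $\Gamma_C$. Duals are spaces of anti-linear forms, and $(\cdot\mid\cdot)$ is the $L^2$ product. For $j\ge0$, define $M_j:\V\to\V'$ by
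\[
\langle M_j\E,\F\rangle=(\curl\E\mid\curl\F)-(\K_j\E\mid\F).
\]
We call $\omega$ an \emph{eigenfrequency} if $M_0$ is not injective. A datum $\ell\in\V'$ is \emph{admissible} if it is smooth as a distribution in $\Omega$. The main examples are the \emph{antenna data}
\[
\mathbf A:=\{\ell\in\V':\ \ell=0\text{ on }\mathbf H_0(\curl;\Omega)\},
\]
which correspond to the condition $\curl\E\times\boldsymbol n=\ii\omega\mu_0\boldsymbol j_A$ for a surface current $\boldsymbol j_A$ on $\Gamma_A$. For $j\ge1$ the form of $M_j$ is coercive \cite[\S4.2]{BHLRB}, so $M_j\E_j=\ell$ has a unique solution. Up to a constant factor, the absorbed power is
\begin{equation}\label{power}
Q_j(\ell):=(\Im\K_j\,\E_j\mid\E_j)=-\Im\langle\ell,\E_j\rangle .
\end{equation}

\subsection{Resonance rays}
The electrostatic dispersion relation is $p=0$, where
\[
p(x,\xi):=\xi\cdot\K_0(x)\xi=S\,|\xi_\perp|^2+P\,\xi_\parallel^2,\qquad \xi_\parallel=\bb\cdot\xi .
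\]
Let $\Sigma$ be the zero set of $p$ in $\Omega\times(\mathbb R^3\setminus0)$. Its projection is the \emph{resonant zone} $\cR=\{SP\le0\}$, a compact subset of $\Omega$. A \emph{ray} is an integral curve in $\Sigma$ of
\begin{equation}\label{field}
\cH:=|\xi|^{-1}\left(\partial_xp\cdot\partial_\xi-\partial_\xi p\cdot\partial_x\right).
\end{equation}
The flow $\varphi_\tau$ of $\cH$ commutes with positive dilations of $\xi$, so it is complete on $\Sigma$. For $\rho=(x,\xi)$ we write $\lambda\rho=(x,\lambda\xi)$. As $p$ is even in $\xi$,
\begin{equation}\label{reverse}
\varphi_\tau(-\rho)=-\varphi_{-\tau}(\rho).
\end{equation}

\begin{hpthss}[non-trapping]\label{hyp-2}
On every ray, $\sup_{\tau\in\mathbb R}|\xi(\tau)|=\infty$.
\end{hpthss}

Let $\Lambda_+$ be the set of points of $\Sigma$ whose ray has $|\xi(\tau)|$ bounded for $\tau\le0$, and let $\Lambda_-=-\Lambda_+$. The common projection $Z\subset\cR$ of these invariant cones is the \emph{heating set}. An \emph{escape function} is a smooth real function $G$, defined near $\Sigma$ and homogeneous of degree one, with $\cH G>0$ on $\Sigma$. The description of $\Lambda_\pm$ below is essentially that of~\cite{CdV}. The averaging formula is of a kind familiar in hyperbolic dynamics~\cite{Lew}.

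\begin{lmm}\label{lem-escape}
Hypothesis~\ref{hyp-2} holds if and only if there is an escape function. In that case $\Lambda_+$ and $\Lambda_-$ are closed and disjoint, and every escape function satisfies $\pm G>0$ on $\Lambda_\pm$. On any closed cone in $\Sigma\setminus\Lambda_\pm$, some escape function satisfies $\pm G<0$.
\end{lmm}
\begin{proof}
Write $r=|\xi|$ and note that $|\cH r|\le Cr$. Under Hypothesis~\ref{hyp-2}, compactness gives $T_0$ such that each $\rho\in\Sigma$ has $r(\varphi_\tau\rho)\ge2r(\rho)$ for some $|\tau|\le T_0$. By iteration, $r(\varphi_\tau\rho)\ge2^kr(\rho)$ for some $|\tau|\le kT_0$. With $T=kT_0+1$, set
\[
G=\int_0^T(T-\tau)\,(r\circ\varphi_\tau-r\circ\varphi_{-\tau})\,d\tau .
\]
On $\Sigma$ we get $\cH G=\int_{-T}^Tr\circ\varphi_\tau\,d\tau-2Tr\ge(c\,2^k-2T)\,r$, which is positive for large $k$.

Conversely, an escape function satisfies $\cH G\ge cr\ge c'|G|$ on $\Sigma$. If $G\le0$ somewhere on a ray, then $G\to-\infty$ and $r\to\infty$ as $\tau\to-\infty$. If $G\ge0$ on the whole ray, then $\int_{-\infty}^0r\,d\tau<\infty$, so $r$ is bounded for $\tau\le0$. Hence
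\[
\Lambda_+=\{G\circ\varphi_\tau\ge0\text{ for all }\tau\}=\{G\circ\varphi_\tau>0\text{ for all }\tau\},
\]
and the same holds for $\Lambda_-$ with opposite signs. These sets are closed and disjoint, so no ray is bounded. For the last assertion, take $G\circ\varphi_{\mp\tau}$ with $\tau$ large.
\end{proof}

\subsection{A criterion for lower hybrid waves}
\label{sub-lh}
Suppose that all densities are constant multiples of one function $N$. Then $S=1-\sigma N$ and $P=1-\varpi N$, where $\varpi$ is constant and $\sigma(x)$ depends only on $|\B(x)|$. We speak of the \emph{lower hybrid range} if $0<\sigma<\varpi$ on $\overline\Omega$. For a neutral plasma with one ion species, this is the case when $2\omega_{ci}\le\omega<|\omega_{ci}\omega_{ce}|^{1/2}$. The resonant zone is then $\{1/\varpi\le N\le1/\sigma\}$.

\begin{prpstn}\label{pro-crit}
In the lower hybrid range, suppose that $\nabla N\neq0$ on $\cR$, and let $\X=-\nabla N/|\nabla N|$. If
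\begin{equation}\label{crit}
\frac{|\nabla N|}{N}>\frac{|\X\cdot\nabla\sigma|}{\sigma}+2\,|\nabla\X|+\sqrt{\frac\varpi\sigma}\;\big|[\X,\bb]\big|\qquad\text{on }\cR,
\end{equation}
where $[\cdot,\cdot]$ is the Lie bracket, then $G=\X\cdot\xi$ is an escape function.
\end{prpstn}
\begin{proof}
We have $p=S|\xi|^2-(S-P)\xi_\parallel^2$. On $\Sigma$ there holds $N(\sigma|\xi_\perp|^2+\varpi\xi_\parallel^2)=|\xi|^2$, and therefore
\[
|\xi|\,\cH G=\frac{|\nabla N|}{N}|\xi|^2-N(\X\cdot\nabla\sigma)|\xi_\perp|^2-2S\,\xi\cdot(\nabla\X)\xi-2(S-P)\,\xi_\parallel\,[\X,\bb]\cdot\xi .
\]
Moreover $0\le S\le1$, $N\le1/\sigma$, and
\[
(S-P)^2\xi_\parallel^2=(S-P)S\,|\xi|^2\le\frac\varpi\sigma(1-S)S\,|\xi|^2\le\frac{\varpi}{4\sigma}|\xi|^2 .
\]
Thus \eqref{crit} gives $\cH G>0$.
\end{proof}

\begin{rmrk}\label{rmk-example}
The right-hand side of \eqref{crit} involves $N$ only through the shape of its level surfaces. Take any $\B$ for which $\omega$ is in the lower hybrid range, and any smooth $u$, negative on $\Gamma$, which attains $0$ as a regular value. Let $N_0>0$ be a smooth profile with $N_0'>0$, $N_0(-\infty)$ small and $N_0(+\infty)>\max1/\sigma$. For small $d$, the density $N=N_0(u/d)$ satisfies Hypothesis~\ref{hyp-1} and \eqref{crit}, since $|\nabla N|/N\ge c/d$ on $\cR\ne\emptyset$. Neither symmetry nor flux surfaces are needed.
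\end{rmrk}

\section{Uniform estimates}
\label{sec-est}

\subsection{Functional setting}
We write $\|\cdot\|_r$ for the norm of $H^r(\mathbb R^3)$ and $\|\cdot\|$ for the $L^2$ norm. Fix real cut-offs $\chi_0,\chi\in C_c^\infty(\Omega)$ such that $\chi_0=1$ near the set where $\K_0$ is not positive definite, and $\chi=1$ on an open set $\Omega_0\supset\supp\chi_0$. For $s>0$, let $\Y_s\subset\mathcal D'(\Omega)^3$ be the completion of $\V$ for the norm
\[
\|\E\|_{\Y_s}^2=\|\chi\E\|_{-s}^2+\|(1-\chi)\E\|_{\V}^2 .
\]
The dual $\Y_s'$ embeds in $\V'$, and restriction maps it continuously to $H^s_{\rm loc}(\Omega_0)$. It contains the admissible data and the $H^s$ fields with compact support in $\Omega$. On $\mathbf A$, its norm is equivalent to that of $\V'$.

Fix real test fields $\tht_k$ spanning a dense subspace of $C_c^\infty(\Omega)^3$, with $\|\tht_k\|_k\le2^{-k}$, and set
\[
\Theta\E:=\sum_{k\ge1}(\E\mid\tht_k)\,\tht_k .
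\]
This operator is compact from any $\Y_s$ to any $\Y_r'$, and its values are admissible.

\medbreak

We use the standard calculus of pseudodifferential operators \cite[\S18.1]{Hor}; $\Psi^m$ denotes those of order $m$ with kernel compactly supported in $\Omega\times\Omega$. Let $(u_j)$ be bounded in some local Sobolev space on $\Omega$. We say that $u_j$ \emph{is $H^r$ at} $\rho$ if $Bu_j$ is bounded in $H^r$, \emph{uniformly in $j$}, for some $B\in\Psi^0$ elliptic at $\rho$. This condition is open and conic in $\rho$. If it holds on the microsupport of $B\in\Psi^m$, then $Bu_j$ is bounded in $H^{r-m}$.

\begin{rmrk}\label{rmk-adj}
Reversing $\B$ changes $\K_0$ into $\K_0^T=\overline{\K_0}$, and preserves $p$ and the eigenfrequencies. If $M_j^*\F=\ell$, then $\overline\F$ solves the problem with datum $\overline\ell$ and tensor $\K_j^T$, which is absorbing. Hence each result on $M_j$ has a counterpart for $M_j^*$, with $\xi$ changed into $-\xi$ and $\Lambda_+$ into $\Lambda_-$.
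\end{rmrk}

\subsection{Estimates in the resonant zone}
Let $(\K_j)$ be absorbing, and let $\E_j$, bounded in some local Sobolev space, satisfy
\begin{equation}\label{eq-j}
\curl\curl\E_j-\K_j\E_j=\ell_j\quad\text{in }\Omega .
\end{equation}
Take $\chi_1\in C_c^\infty(\Omega)$ equal to $1$ on the region under study, and set
\[
\phi_j=-(1-\Delta)^{-1}\dive(\chi_1\E_j),\qquad \ww_j=(1-\Delta)^{-1}(1+\curl\curl)(\chi_1\E_j).
\]
With $L_j:=-\dive\K_j\grad$, we have on this region
\begin{equation}\label{split}
\begin{gathered}
\E_j=\grad\phi_j+\ww_j,\qquad(1-\Delta)\ww_j=(1+\K_j)\E_j+\ell_j,\\
L_j\phi_j=\dive(\K_j\ww_j+\ell_j).
\end{gathered}
\end{equation}
So, at a point where $\E_j$ is $H^t$ and $\ell_j$ is $H^r$,
\begin{equation}\label{gain}
\phi_j\text{ is }H^{t+1},\qquad\ww_j\text{ is }H^{\min(t,r)+2},\qquad L_j\phi_j\text{ is }H^{\min(t+2,r)-1}.
\end{equation}

\begin{lmm}\label{lem-ell}
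If $\ell_j$ is $H^r$ at $\rho\notin\Sigma$, so are $\E_j$ and $\curl\E_j$. The same holds for a single solution with the tensor $\K_0$. For a fixed $j\ge1$, it also holds at $\rho\in\Sigma$.
\end{lmm}
\begin{proof}
In each case the symbols $\xi\cdot\K_j\xi$ are uniformly elliptic near $\rho$. By \eqref{split} and \eqref{gain}, the regularity $H^t$ of $\E_j$ improves to $H^{\min(t+2,r)}$. Iterate, and use $\curl\E_j=\curl\ww_j$.
\end{proof}

From here to the end of \S\ref{sec-lim} we assume Hypothesis~\ref{hyp-2}.

\begin{prpstn}\label{pro-radial}
Let $\frac12<s<1$ and $r>\frac12$. Let $\E_j$ satisfy \eqref{eq-j} and be bounded in $H^{-s}_{\rm loc}(\Omega)$.
\begin{enumerate}
\item If $G$ is an escape function and $\ell_j$ is $H^r$ on $\Sigma\cap\{G<0\}$, then $\E_j$ is $H^{r-1}$ on this set.
\item If $\ell_j$ is $H^r$ on $\Sigma$, then $\E_j$ is $H^{r-1}$ on $\Sigma\setminus\Lambda_+$, and $H^{-s'}$ on $\Sigma$ for every $s'>\frac12$.
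\end{enumerate}
\end{prpstn}
\begin{proof}
Let $g=G/|\xi|$, and let $\cH_j$ be the field \eqref{field} with $\Re(\xi\cdot\K_j\xi)$ in place of $p$. For small $\eta>0$ and large $j$, we have on a fixed conic neighbourhood of $\Sigma$
\[
\cH_jG\ge c|\xi|,\qquad\text{and}\qquad\cH_jg\ge0\ \text{ where }|g|\le\eta .
\]
By Lemma~\ref{lem-ell} we may discard the other values of $j$. Let $\psi$ be smooth and non-decreasing, with $\psi=0$ on $(-\infty,\eta/2]$ and $\psi=1$ on $[\eta,\infty)$. Let $\zeta\ge0$ be homogeneous of degree zero, equal to $1$ near $\Sigma$ and supported close to $\Sigma$. For $m\ne0$ put
\[
\beta=\zeta\,\psi(-g)\,|G|^m\quad\text{if }m>0,\qquad\beta=\zeta\,\psi(g)\,|G|^m\quad\text{if }m<0 .
\]
Let $\mathcal X$ be the part of $\supp\beta$ which lies in $\supp(1-\zeta)$ or, when $m<0$, in $\{g\le\eta\}$. Outside $\mathcal X$ we have $-\beta\,\cH_j\beta\ge c\beta^2$, with a new $c>0$.

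\smallbreak

\emph{Claim.} Suppose that $\ell_j$ is $H^{m+1/2}$ and $\E_j$ is $H^{m-1}$ on $\supp\beta$, and that $\E_j$ is $H^{m-1/2}$ on $\mathcal X\cap\Sigma$. Then $\E_j$ is $H^{m-1/2}$ where $\beta>0$.

\smallbreak

By \eqref{gain}, on $\supp\beta$ the sequences $\phi_j$, $\ww_j$ and $L_j\phi_j$ are respectively $H^m$, $H^{m+1}$ and $H^{m-1/2}$. Using Lemma~\ref{lem-ell} off $\Sigma$, we see that $\phi_j$ is $H^{m+1/2}$ on $\mathcal X$. We can thus choose a real symbol $e$ of degree $m+\frac12$, supported where $\phi_j$ is $H^{m+1/2}$, such that
\begin{equation}\label{symb}
-|\xi|\,\beta\,\cH_j\beta\ge c\,|\xi|\beta^2-e^2\qquad\text{for all }j .
\end{equation}
Let $B=B^*\in\Psi^m$ have principal symbol $\beta$ and microsupport in $\supp\beta$. Write $L_j=L_j'+\ii L_j''$ with $L_j'$ and $L_j''$ symmetric, so that $L_j''=-\dive\Im\K_j\grad\ge0$. For each fixed $j$, $\phi_j$ is $H^{m+3/2}$ on $\supp\beta$ by Lemma~\ref{lem-ell}. This justifies the identity
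\begin{align*}
\Im(BL_j\phi_j\mid B\phi_j)={}&\big(\tfrac1{2\ii}[B^2,L_j']\phi_j\mid\phi_j\big)+(L_j''B\phi_j\mid B\phi_j)\\
&+\tfrac12\big([B,[B,L_j'']]\phi_j\mid\phi_j\big).
\end{align*}
The second term on the right is non-negative. The third is bounded, because the double commutators form a bounded family of order $2m$. The operator in the first term has order $2m+1$, and its principal symbol is the left-hand side of \eqref{symb}. The sharp G{\aa}rding inequality \cite[Thm~18.1.14]{Hor}, applied after cutting off $\phi_j$ microlocally near $\supp\beta\cup\supp e$, yields
\[
c\,\|B\phi_j\|_{1/2}^2\le\|BL_j\phi_j\|_{-1/2}\,\|B\phi_j\|_{1/2}+C .
\]
Hence $B\phi_j$ is bounded in $H^{1/2}$, and the claim follows from \eqref{split}.

\smallbreak

As regularity is an open condition, it suffices to check the assumptions of the claim on $\Sigma$ and then to shrink $\supp\zeta$. For $m>0$ the set $\mathcal X\cap\Sigma$ is empty, and the claim applies with $m=\min(r-\frac12,1-s)$. Since $\eta$ is arbitrarily small, $\E_j$ is $H^{m-1/2}$ on $\Sigma\cap\{G<0\}$. We then increase $m$ by steps of at most $\frac12$ up to $r-\frac12$. This proves (1), and the first part of (2) follows by Lemma~\ref{lem-escape}. For the second part, take $\eta$ so small that $g>\eta$ on $\Lambda_+$, and $m=\frac12-s'$. Then $m-1<-s$, and $\E_j$ is $H^{r-1}$ on $\mathcal X\cap\Sigma$, so the claim applies again.
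\end{proof}

Only the sign of $\Im\K_j$ enters the uniform bounds. This is why the absorption mechanism will be irrelevant.

\subsection{Estimates up to the wall}

\begin{lmm}\label{lem-wall}
Let $\frac12<s<1$. Let $\E_j\in\V$ be bounded in $\Y_s$, with $M_j\E_j$ bounded in $\Y_s'$. Then $(1-\chi_0)\E_j$ is bounded in $\V$. If moreover $\E_j\rightharpoonup0$ in $\Y_s$ and $M_j\E_j\to0$ in $\Y_s'$, then $\E_j\to0$ in $\Y_s$.
\end{lmm}
\begin{proof}
Choose a Hermitian field $\widehat{\K}$, uniformly positive definite and equal to $\K_0$ on $\supp(1-\chi_0)$, and let $\widehat M$ be the associated operator. Split $\V=\V_0\oplus\V_1$ orthogonally, where $\V_0$ consists of the gradients of $H^1$ functions vanishing on $\Gamma_C$. The space $\V_1$ embeds compactly in $L^2$ \cite{Joch,BPS}. Modulo compact forms, that of $\widehat M$ is therefore $-(\widehat{\K}\,\cdot\mid\cdot)$ on $\V_0$ plus the scalar product of $\V$ on $\V_1$. Thus $\widehat M$ is Fredholm, and finitely many $\tht_k$ separate the points of its kernel. As $\K_j\to\K_0$, the fields $\F_j=(1-\chi_0)\E_j$ satisfy, for some $k_0$ and all large $j$,
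\[
\|\F_j\|_{\V}\le C\|M_j\F_j\|_{\V'}+C\sum_{k\le k_0}|(\F_j\mid\tht_k)| .
\]
On the other hand, for $\F\in\V$,
\[
\langle M_j\F_j,\F\rangle=\langle M_j\E_j,(1-\chi_0)\F\rangle-(\nabla\chi_0\times\E_j\mid\curl\F)+(\curl\E_j\mid\nabla\chi_0\times\F).
\]
Near $\supp\nabla\chi_0$, both $\E_j$ and $\curl\E_j$ are bounded in $H^s$ by Lemma~\ref{lem-ell}. So $\F_j$ is bounded in $\V$. Under the additional assumptions, Rellich's theorem gives $\F_j\to0$ in $\V$. Finally, $\chi_0\E_j$ is bounded in $H^{-s'}$ for $\frac12<s'<s$ by Lemma~\ref{lem-ell} and Proposition~\ref{pro-radial}(2), so it tends to zero in $H^{-s}$.
\end{proof}

\section{Well-posedness of the limit problem}
\label{sec-lim}

\subsection{An auxiliary problem}
We first add the fixed absorbing term $-\ii\Theta$. The form of $M_j-\ii\Theta$ is coercive for $j\ge1$; let $R_j$ be the inverse of this operator. We set
\[
\delta_j:=\|\K_j-\K_0\|_{C^n(\overline\Omega)},
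\]
where the integer $n\ge1$, which does not depend on the absorbing sequence, is fixed in the next proof.

\begin{lmm}\label{lem-aux}
Let $\frac12<s<1$. The operators $R_j$ and $R_j^*$ are uniformly bounded from $\Y_s'$ to $\Y_s$. There is an operator $R$, independent of the absorbing sequence, such that
\[
\|R_j-R\|_{\Y_{s+1}'\to\Y_{s+1}}=O(\delta_j).
\]
If $\ell$ is admissible, then $\WF(R\ell)\subset\Lambda_+$.
\end{lmm}
\begin{proof}
If the bound fails, then along a subsequence there are $\E_j$ of norm $1$ in $\Y_s$ with $(M_j-\ii\Theta)\E_j\to0$ in $\Y_s'$. Taking imaginary parts,
\[
\sum_k|(\E_j\mid\tht_k)|^2\le-\Im\langle(M_j-\ii\Theta)\E_j,\E_j\rangle\to0 .
\]
Hence $\E_j\rightharpoonup0$, $\Theta\E_j\to0$ and $M_j\E_j\to0$, in contradiction with Lemma~\ref{lem-wall}. The bound on $R_j^*$ follows by duality.

Choose $B_\pm\in\Psi^0$ equal to the identity microlocally near $\Lambda_\pm$, with disjoint microsupports and kernels supported where $\chi_0=1$. Let $\ell,\ell'$ range over the unit ball of $\Y_{s+1}'$, and put $\E=R_j\ell$, $\F=R_k^*\ell'$. Then $B_+\E$ and $B_-\F$ are bounded in $H^{-s}$. Since $M_j\E=\ell+\ii\Theta\E$ is bounded in $\Y'_{s+1}$, the results of \S\ref{sec-est} show that $\E-B_+\E$ is bounded in $L^2(\Omega)\cap H^s_{\rm loc}(\Omega_0)$. By Remark~\ref{rmk-adj}, so is $\F-B_-\F$. These bounds are uniform in $\ell$ and $\ell'$, because the data in \S\ref{sec-est} may depend on $j$.

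For a smooth matrix field $\kappa$, the operator $B_-^*\kappa B_+$ is smoothing. Its norm from $H^{-1}$ to $H^1$ is at most $C\|\kappa\|_{C^n}$ for some $n\ge1$. Splitting $(\kappa\E\mid\F)$ into four terms, we obtain $|(\kappa\E\mid\F)|\le C\|\kappa\|_{C^n}$. As $R_j-R_k=R_k(\K_j-\K_k)R_j$, this means
\[
\|R_j-R_k\|_{\Y_{s+1}'\to\Y_{s+1}}\le C\,\|\K_j-\K_k\|_{C^n}.
\]
Thus $R_j$ converges at the stated rate. Two absorbing sequences can be interlaced into one, so they have the same limit. The last assertion follows from Lemma~\ref{lem-ell} and Proposition~\ref{pro-radial}(2), with $r$ arbitrary.
\end{proof}

\subsection{Generalised solutions and solutions of finite energy}
Let $\E$ be the sum of an element of $\V$ and a distribution with compact support in $\Omega$. Then $\langle M_0\E,\F\rangle$ makes sense for $\F\in\V\cap C^\infty(\Omega)$. We call $\E$ a \emph{generalised solution} with datum $\ell$ if this quantity equals $\langle\ell,\F\rangle$ for all such $\F$. Note that $\langle\ell',\E\rangle$ is defined for every admissible $\ell'$.

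\begin{lmm}\label{lem-green}
Let $\E$, $\F$ be generalised solutions with admissible data $\ell$, $\ell'$. If $\WF(\E)\cap\WF(\F)=\emptyset$, then $\langle\ell,\F\rangle=\overline{\langle\ell',\E\rangle}$.
\end{lmm}
\begin{proof}
By Lemma~\ref{lem-ell}, $(1-\chi_0)\E$ and $(1-\chi_0)\F$ belong to $\V\cap C^\infty(\Omega)$. So the symmetry of $M_0$ has only to be checked on the pair $\chi_0\E$, $\chi_0\F$. It holds there because the Hermitian pairing, together with integration by parts, extends to compactly supported distributions with disjoint wave front sets \cite[\S8.2]{Hor}.
\end{proof}

\begin{lmm}\label{lem-energy}
Let $\frac12<s<1$.
\begin{enumerate}
\item If $\E\in\V$ and $\ell=M_0\E$ is admissible, then $\E$ is smooth in $\Omega$.
\item Let $\ell'\in\Y_{s+1}'$. Then $\E=R\ell'$ is a generalised solution with datum $\ell=\ell'+\ii\Theta\E$. If $\Im\langle\ell,\E\rangle=0$, then $\E\in\V$ and $M_0\E=\ell$.
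\end{enumerate}
\end{lmm}
\begin{proof}
We use the sequence $\K_j=\K_0+\ii\nu_j$.

(1) We have $\E-R_j(\ell-\ii\Theta\E)=-\ii\nu_jR_j\E$. For a test field $\tht$, taking imaginary parts gives $\nu_j\|R_j^*\tht\|^2\le|(\tht\mid R_j^*\tht)|\le C$. Hence $\nu_j(R_j\E\mid\tht)=O(\nu_j^{1/2})$, and $\E=R(\ell-\ii\Theta\E)$. It follows that $\WF(\E)\subset\Lambda_+$. By Remark~\ref{rmk-adj} we also have $\WF(\E)\subset\Lambda_-$, so this set is empty.

(2) The fields $\E_j=R_j\ell'$ satisfy $M_j\E_j=\ell'+\ii\Theta\E_j$, and the first assertion follows in the limit. By Lemma~\ref{lem-aux},
\[
\nu_j\|\E_j\|^2=-\Im\langle\ell'+\ii\Theta\E_j,\E_j\rangle=-\Im\langle\ell,\E\rangle+O(\nu_j).
\]
If $\Im\langle\ell,\E\rangle=0$, then $\E_j$ is bounded in $L^2$. As $\langle M_j\E_j,\E_j\rangle$ is bounded, $\E_j$ is bounded in $\V$.
\end{proof}

By Lemma~\ref{lem-escape}, for a given plasma, Hypotheses~\ref{hyp-1} and~\ref{hyp-2} define an open set of frequencies.

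\begin{prpstn}\label{pro-discrete}
The eigenfrequencies have no accumulation point in this set.
\end{prpstn}
\begin{proof}
Let $t_j\omega$ be eigenfrequencies, with $t_j\to1$ and $t_j\ne1$. Let $\E_j$ be eigenfields of norm $1$ in $\Y_s$, where $\frac12<s<1$. They are smooth in $\Omega$ by Lemma~\ref{lem-energy}(1). Set $\K_j=t_j^2\K_0(t_j\omega)+\ii\nu_j$, with $\nu_j\downarrow0$ so fast that $M_j\E_j=-\ii\nu_j\E_j\to0$ in $\Y_2'$. By Lemma~\ref{lem-wall}, a subsequence has a weak limit $\E\neq0$. Proposition~\ref{pro-radial}(2) applies to both $\E_j$ and $\overline{\E_j}$, so $\E_j$ is $H^1$ on all of $\Sigma$. Thus $\E_j$ is bounded in $\V$, and $M_0\E=0$. The equality
\[
t^{-1}(\curl\E_j\mid\curl\E)=(t\,\K_0(t\omega)\E_j\mid\E)
\]
now holds for $t=t_j$ and for $t=1$. The difference quotient gives, in the limit,
\[
-\|\curl\E\|^2=(\partial_\omega(\omega\K_0)\E\mid\E).
\]
But \eqref{stix} shows that $\partial_\omega(\omega\K_0)\ge1$, a contradiction.
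\end{proof}

\subsection{The limiting absorption principle}

\begin{thrm}\label{thm-lap}
Assume Hypotheses~\ref{hyp-1} and~\ref{hyp-2}, and that $\omega$ is not an eigenfrequency. Let $\ell$ be admissible and $s>\frac12$.
\begin{enumerate}
\item There is a unique generalised solution $\E_+$ with datum $\ell$ which satisfies the radiation condition
\begin{equation}\label{rad}
\WF(\E_+)\cap\Lambda_-=\emptyset .
\end{equation}
Moreover, $\WF(\E_+)\subset\Lambda_+$ and $\|\E_+\|_{\Y_s}\le C\|\ell\|_{\Y_s'}$.
\item For every absorbing sequence, $M_j^{-1}$ is uniformly bounded from $\Y_s'$ to $\Y_s$. The fields $\E_j=M_j^{-1}\ell$ tend to $\E_+$ in $C^\infty(\Omega\setminus Z)$, and
\[
\|\E_j-\E_+\|_{\Y_s}=O(\delta_j^\alpha)\qquad\text{if }0<\alpha\le1\text{ and }\alpha<s-\tfrac12 .
\]
\item The absorbed power satisfies
\[
Q_j(\ell)=Q(\ell)+O(\delta_j),\qquad Q(\ell):=-\Im\langle\ell,\E_+\rangle .
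\]
The power absorbed outside any neighbourhood of $Z$ is $O(\delta_j)$.
\item There holds $Q(\ell)=0$ if and only if $M_0\E=\ell$ has a solution in $\V$. In that case the solution is $\E_+$, and it is smooth in $\Omega$.
\end{enumerate}
\end{thrm}
\begin{proof}
Take first $\frac12<s<1$. The operator $\Theta R$ is compact on $\Y_{s+1}'$. If $\ell'+\ii\Theta R\ell'=0$, then Lemma~\ref{lem-energy}(2) puts $R\ell'$ in the kernel of $M_0$, so $R\ell'=0$ and $\ell'=0$. Hence $1+\ii\Theta R$ is invertible on $\Y_{s+1}'$, and $(1+\ii\Theta R_j)^{-1}$ converges to its inverse at the rate $\delta_j$. Now
\[
M_j^{-1}=R_j(1+\ii\Theta R_j)^{-1}=R_j-\ii R_j(1+\ii\Theta R_j)^{-1}\Theta R_j .
\]
The second expression gives the uniform bound from $\Y_s'$ to $\Y_s$. The first gives
\begin{equation}\label{rate}
\|M_j^{-1}-\cS_+\|_{\Y_{s+1}'\to\Y_{s+1}}=O(\delta_j),\qquad\cS_+:=R(1+\ii\Theta R)^{-1}.
\end{equation}
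Thus $\E_+=\cS_+\ell$ is a generalised solution and satisfies the bound in (1). Both bounds persist for larger $s$. The rates in (2) follow from \eqref{rate} and the interpolation inequality $\|\cdot\|_{\Y_{s+\alpha}}\le\|\cdot\|_{\Y_s}^{1-\alpha}\|\cdot\|_{\Y_{s+1}}^\alpha$, with $s$ close to $\frac12$.

By Lemma~\ref{lem-ell} and Proposition~\ref{pro-radial}(2), $\E_j$ is $H^r$ off $\Lambda_+$ for every $r$. This gives $\WF(\E_+)\subset\Lambda_+$ and the convergence in $C^\infty(\Omega\setminus Z)$. With the bound in $\Y_s$, it also bounds $\E_j$ in $L^2$ outside any neighbourhood of $Z$. Then (3) follows from \eqref{power} and \eqref{rate}.

By Remark~\ref{rmk-adj}, $\cS_-:=\lim(M_j^*)^{-1}$ has the same properties with $\Lambda_-$ in place of $\Lambda_+$. Let $\E$ be a generalised solution with zero datum which satisfies \eqref{rad}. Lemma~\ref{lem-green} with $\F=\cS_-\tht$ gives $(\tht\mid\E)=0$ for every test field $\tht$. This proves uniqueness.

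If $Q(\ell)=0$, then Lemma~\ref{lem-energy}(2) with $\ell'=(1+\ii\Theta R)^{-1}\ell$ shows that $\E_+\in\V$. Conversely, a solution in $\V$ is smooth by Lemma~\ref{lem-energy}(1). It therefore equals $\E_+$, and $\langle\ell,\E_+\rangle=\langle M_0\E_+,\E_+\rangle$ is real.
\end{proof}

\begin{rmrk}\label{rmk-eigen}
Eigenfrequencies must be excluded, with or without Hypothesis~\ref{hyp-2}. Let $M_0\F=0$, $\langle\ell,\F\rangle\ne0$ and $\K_j=\K_0+\ii\nu_j$. Then $\langle\ell,\F\rangle=-\ii\nu_j(\E_j\mid\F)$, so $|\langle\ell,\E_j\rangle|\ge Q_j(\ell)=\nu_j\|\E_j\|^2\ge c/\nu_j$.
\end{rmrk}

\section{Wave packets and resonant heating}
\label{sec-heat}

\subsection{Wave packets}
Hypothesis~\ref{hyp-2} is not needed in this subsection. We parametrise a ray by $t$, with $dt=|\xi|\,d\tau$, so that
\begin{equation}\label{ray-t}
\dot x=-|\xi|^{-2}\partial_\xi p,\qquad\dot\xi=|\xi|^{-2}\partial_xp,\qquad\xi\cdot\dot x=0 .
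\end{equation}
Let $I$ be a compact interval. A \emph{packet} is a family $\ee^{\ii\Phi(t,x)/h}a(t,x;h)$, with $t\in I$ and $h\downarrow0$. Here $a\sim\sum_{k\ge0}h^ka_k$ is smooth and supported near $x=x(t)$ in $\Omega_0$, and the smooth phase satisfies
\begin{equation}\label{phase}
\Phi=\xi(t)\cdot(x-x(t))+O(|x-x(t)|^2),\qquad\Im\Phi\ge c\,|x-x(t)|^2 .
\end{equation}
We use two standard facts from the complex WKB, or Gaussian beam, method \cite{MS,Ral}. First, a classical pseudodifferential operator of order $m$ maps a packet to $h^{-m}$ times a packet with the same phase, up to $O(h^\infty)$ in $C^\infty$. In doing so it multiplies $a_0(t,x(t))$ by its principal symbol at $(x(t),\xi(t))$. Second, if $\mathcal A$ is a classical scalar operator with principal symbol $p/|\xi|^2$, there is a packet $\phi_h$ with $a_0(t,x(t))\ne0$ and $(\ii h\partial_t+\mathcal A)\phi_h=O(h^\infty)$. It is obtained by solving the eikonal and transport equations to infinite order along the ray.

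\begin{lmm}\label{lem-packet}
There are vector packets $\W_h$, $\widetilde\W_h$, with the same phase and with amplitudes differing by $O(h^2)$, such that
\begin{equation}\label{packet}
M_0\W_h=\ii h\,\partial_t\widetilde\W_h+O(h^\infty).
\end{equation}
Their leading amplitude at $x(t)$ is a non-zero multiple of $\xi(t)$, and $h^{-3/2}\|\W_h(t)\|^2\to1$ uniformly on $I$.
\end{lmm}
\begin{proof}
We compute with properly supported operators, modulo smoothing ones. Let $\Pi=\grad\Delta^{-1}\dive$, and use an elliptic parametrix to define
\[
\mathcal T=\grad+\big(-\Delta-(1-\Pi)\K_0\big)^{-1}(1-\Pi)\K_0\grad .
\]
The second term has order $-1$. The field $\ww=(\mathcal T-\grad)\phi$ satisfies $-\Delta\ww=(1-\Pi)\K_0\mathcal T\phi$, hence $\dive\ww=0$. Therefore
\[
M_0\mathcal T\phi=-\Delta\ww-\K_0\mathcal T\phi=-\grad\mathcal A\phi,\qquad\mathcal A:=\Delta^{-1}\dive\K_0\mathcal T,
\]
and $\mathcal A$ has principal symbol $p/|\xi|^2$. We take $\W_h=h\mathcal T\phi_h$ and $\widetilde\W_h=h\grad\phi_h$, up to $O(h^\infty)$.

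By \eqref{phase}, $h^{-3/2}\|\W_h(t)\|^2$ has a positive limit. As $(M_0\W_h\mid\W_h)$ is real, \eqref{packet} gives $\Re(\partial_t\widetilde\W_h\mid\W_h)=O(h^\infty)$, so $\partial_t\|\W_h\|^2=O(h^{5/2})$. The limit is thus constant, and we normalise it to $1$.
\end{proof}

\subsection{Necessity of the non-trapping condition}

\begin{thrm}\label{thm-nec}
Under Hypothesis~\ref{hyp-1}, the following are equivalent.
\begin{enumerate}
\item Hypothesis~\ref{hyp-2} holds and $\omega$ is not an eigenfrequency.
\item There is a closed cone $\Lambda$, disjoint from $-\Lambda$, with the following property. For every absorbing sequence, and every sequence $\ff_j$ bounded in $H^1$ and supported in a fixed compact subset of $\Omega$, the sequence $M_j^{-1}\ff_j$ is bounded in $H^{-1}_{\rm loc}(\Omega)$ and is $H^0$ off $\Lambda$.
\end{enumerate}
\end{thrm}
\begin{proof}
By Theorem~\ref{thm-lap}, Lemma~\ref{lem-ell} and Proposition~\ref{pro-radial}(2), (1) implies (2) with $\Lambda=\Lambda_+$.

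Assume (2). Remark~\ref{rmk-eigen}, with a test field as datum, shows that $\omega$ is not an eigenfrequency. Suppose that $|\xi|\le1$ on the ray through $\rho$. By \eqref{reverse} we may assume $\rho\notin\Lambda$. Take $B\in\Psi^0$ with microsupport disjoint from $\Lambda$ and with principal symbol $\beta$ such that $\beta(\rho)\ne0$. There are $C,\epsilon_0>0$ such that
\begin{equation}\label{apriori}
\|B\E\|\le C\,\|(M_0-\epsilon)\E\|_1\qquad\text{for }\E\in C_c^\infty(\Omega_0)^3,\ \epsilon\in[-\epsilon_0,\epsilon_0].
\end{equation}
Indeed, otherwise we find $\epsilon_j\to0$ and $\E_j$ with $\|B\E_j\|=j$ and $\|(M_0-\epsilon_j)\E_j\|_1\le1$. Then (2) fails for $\K_j=\K_0+\epsilon_j+\ii\nu_j$, where $\nu_j\downarrow0$ and $\nu_j\|\E_j\|_1\le1$.

Let $\eta\in C_c^\infty(\mathbb R)$ be real, and take packets along the ray on an interval containing $\supp\eta$. By \eqref{packet}, the field $\E_\epsilon=\int\ee^{\ii\epsilon t/h}\eta\,\W_h\,dt$ satisfies
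\[
(M_0-\epsilon)\E_\epsilon=\int\ee^{\ii\epsilon t/h}\big(-\ii h\eta'\,\widetilde\W_h+\epsilon\eta\,(\widetilde\W_h-\W_h)\big)\,dt+O(h^\infty).
\]
We square \eqref{apriori}, integrate over $|\epsilon|\le\epsilon_0$, divide by $2\pi h^{5/2}$, and use Plancherel's formula in $t$. The term in $\widetilde\W_h-\W_h$ contributes $O(h^2)$. Since $\partial_t\Phi$ vanishes at $x(t)$, we have $\|h\partial_t(\eta\W_h)\|=O(h^{5/4})$, so extending the left-hand integral to all real $\epsilon$ costs $O(h)$. As $h\to0$ we obtain
\[
\int\eta^2\,|\beta(x(t),\xi(t))|^2\,dt\le C\int|\eta'|^2\,|\xi(t)|^2\,dt=C\int\Big|\frac{d\eta}{d\tau}\Big|^2|\xi|\,d\tau,
\]
with $C$ independent of $\eta$. Take $\eta=\eta_1(\tau/T)$, with $\eta_1=1$ near $0$. The right-hand side is $O(1/T)$, while the left-hand side is bounded below. This is a contradiction.
\end{proof}

This theorem does not exclude weaker forms of convergence when rays are trapped.

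\subsection{Heating by the antenna}
We now show that $Q$ does not vanish on antenna data. The difficulty is that the antenna is separated from $\cR$ by an elliptic region, through which no singularity propagates. Fix a point of $\Gamma_A$ and a small ball $\mathcal O$ centred there, and let $U$ be the connected component of $\Omega\setminus\cR$ which contains $\mathcal O\cap\Omega$. Both $S$ and $P$ are positive in $U$.

\begin{lmm}\label{lem-ucp}
Let $\F$ be a generalised solution with zero datum. If $\langle\ell,\F\rangle=0$ for all $\ell\in\mathbf A$, then $\F=0$ in $U$.
\end{lmm}
\begin{proof}
The assumption means that $(1-\chi_0)\F\in\mathbf H_0(\curl;\Omega)$. Extend $\F$ by zero, and $\K_0$ smoothly, to $\mathcal O$. Test fields in $\mathcal O$ restrict to elements of $\V$, so $\curl\curl\F=\K_0\F$ in the connected set $U\cup\mathcal O$. There $\F$ is smooth, as in Lemma~\ref{lem-ell}, and it vanishes on an open subset. With $\boldsymbol H=\curl\F$, we have $\Delta\boldsymbol H=-\curl(\K_0\F)$ and
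\[
\sum_{a,b}K_0^{ab}\partial_a\partial_bF_c=\sum_{a,b}K_0^{ab}\partial_a(\partial_bF_c-\partial_cF_b)+\sum_{a,b}K_0^{ab}\partial_a\partial_cF_b .
\]
Since $\partial_c\dive(\K_0\F)=0$, the right-hand sides are of first order in $(\F,\boldsymbol H)$. The left-hand sides are scalar elliptic operators with real symbols $|\xi|^2$ and $p$. Adding their Carleman estimates for a common convexified weight \cite[Chap.~28]{Hor} gives unique continuation for the system, as in~\cite{EY}.
\end{proof}

\begin{thrm}\label{thm-heat}
Under the assumptions of Theorem~\ref{thm-lap}, suppose that some point $x_0\in\partial U\cap\Omega$ satisfies $S(x_0)>0$ and $x_0\notin Z$. Then $\{\ell\in\mathbf A:Q(\ell)=0\}$ is a closed subspace of infinite codimension in $\mathbf A$.
\end{thrm}
\begin{proof}
By Theorem~\ref{thm-lap}(1) and (4), this set is a closed subspace, and $\E_+$ is smooth for each of its elements $\ell$. Lemma~\ref{lem-green} then gives $\langle\ell,\F\rangle=0$ for every generalised solution $\F$ with zero datum. By Lemma~\ref{lem-ucp}, it is enough to show that the restrictions to $U$ of such solutions span a space of infinite dimension.

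\medbreak

\emph{The ray through $x_0$.} As $x_0\in\cR\cap\overline U$ and $S(x_0)>0$, we have $P(x_0)=0$. So the fibre of $\Sigma$ over $x_0$ consists of the non-zero multiples of $\rho_0=(x_0,\bb_0)$, where $\bb_0=\bb(x_0)$. By assumption, $\pm\rho_0\notin\Lambda_+\cup\Lambda_-$.

The ray through $\rho_0$ never returns to this fibre. Indeed, let $\varphi_\tau\rho_0=\lambda\rho_0$ with $\tau\ne0$. If $\lambda>0$, then $|\xi|$ is bounded in one time direction, so $\rho_0\in\Lambda_+\cup\Lambda_-$. If $\lambda<0$, then \eqref{reverse} gives $\varphi_{\tau/2}\rho_0=\lambda\,\varphi_{\tau/2}\rho_0$, which is absurd.

At $\rho_0$ we have $\partial_\xi p=0$ and $\partial_xp=\nabla P$. By the above, $\cH$ is not tangent there to the half-line through $\rho_0$. Hence $\kappa:=S\,|(\nabla P)_\perp|^2$ is positive at $x_0$. Starting \eqref{ray-t} at $\rho_0$, we find $\dot\xi(0)=\nabla P$, $\dot x(0)=0$ and $\ddot x(0)=-2S(\nabla P)_\perp$. Thus
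\[
\frac d{dt}\big[\xi(t)\cdot(x_0-x(t))\big]=\dot\xi(t)\cdot(x_0-x(t))=\kappa t^2+O(t^3),
\]
and \eqref{phase} gives
\begin{equation}\label{airy}
\Phi(t,x_0)=\kappa t^3/3+O(t^4).
\end{equation}

\medbreak

\emph{Approximate solutions.} Let $\eta(t)$ be a cut-off with small support, equal to $1$ near $0$, and put $\F_h^0=\int\eta\,\W_h\,dt$. For every integer $k\ge0$,
\begin{equation}\label{jet}
(\bb_0\cdot\nabla)^k\F_h^0(x_0)=\ii^k\,h^{1/3-k}\,\big(\gamma\,\bb_0+o(1)\big),
\end{equation}
where $\gamma\ne0$ does not depend on $k$. To see this, note that $|\partial_t\Phi|\ge ct^2$, $|\partial_t^2\Phi|\le C|t|$ and $\Im\Phi\ge0$ at $x=x_0$. One integration by parts bounds the contribution of $|t|\ge Th^{1/3}$ by $Ch^{1/3-k}T^{-2}$. On the rest we substitute $t=h^{1/3}v$ and use \eqref{airy}. Letting $h\to0$ and then $T\to\infty$, we obtain \eqref{jet}, where $\gamma$ is a non-zero multiple of
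\[
\int_{\mathbb R}\ee^{\ii\kappa v^3/3}\,dv=2\pi\kappa^{-1/3}\mathrm{Ai}(0)\neq0 .
\]

\medbreak

\emph{Exact solutions.} By \eqref{packet}, $M_0\F_h^0=\ff_h^++\ff_h^-$, with test fields
\[
\ff_h^\pm=-\ii h\int_{\pm t>0}\eta'\,\widetilde\W_h\,dt+O(h^\infty).
\]
So $\F_h=\F_h^0-\cS_+\ff_h^+-\cS_-\ff_h^-$ is a generalised solution with zero datum. It is smooth near $x_0$, because $x_0\notin Z$.

Let $\mathcal C_\pm$ be the cone generated by the part of the ray where $t\in\supp\eta'$ and $\pm t>0$. Let $\mathcal F_\pm$ be the Fr\'echet space of $H^2$ fields with support in $\overline{\Omega_0}$ and wave front set in $\mathcal C_\pm$. The family $h\ff_h^\pm$ is bounded in $\mathcal F_\pm$.

We claim that, for $\ff\in\mathcal F_+$ and every $r$, the field $\E=\cS_+\ff$ is $H^r$ near $x_0$. By Lemma~\ref{lem-escape}, some escape function $G$ is positive on $\mathcal C_+$. By Proposition~\ref{pro-radial}(1), applied to $M_j^{-1}\ff$, the field $\E$ is $H^r$ on $\Sigma\cap\{G<0\}$ for every $r$. The backward rays from $\pm\rho_0$ reach this set. They do not meet $\mathcal C_+$, since the ray through $\rho_0$ never returns over $x_0$.

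If $\E$ is $H^t$ along these two compact arcs, then $L_0\phi$ is $H^{t+1}$ there by \eqref{gain}. For a second-order operator with real principal symbol, $H^{t+2}$ regularity then propagates along bicharacteristics \cite[Thm~26.1.4]{Hor}. Hence $\phi$ is $H^{t+2}$ and $\E$ is $H^{t+1}$ along the arcs. Induction on $t$ and Lemma~\ref{lem-ell} prove the claim. The same holds for $\cS_-$ on $\mathcal F_-$, by Remark~\ref{rmk-adj}.

Each derivative of $\cS_\pm\ff$ at $x_0$ is thus, by mollification, a pointwise limit of continuous functionals of $\ff\in\mathcal F_\pm$. It is continuous by the Banach--Steinhaus theorem. Therefore every derivative of $\cS_\pm\ff_h^\pm$ at $x_0$ is $O(h^{-1})$, whatever its order, and \eqref{jet} holds for $\F_h$ when $k\ge2$.

\medbreak

\emph{Conclusion.} Fix an integer $d$. As $h\to0$, the matrix with entries
\[
\ii^{-k}h^{k-1/3}\;\bb_0\cdot(\bb_0\cdot\nabla)^k\F_{h/m}(x_0),\qquad2\le k\le d+1,\quad1\le m\le d,
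\]
tends to $(\gamma\,m^{k-1/3})$, which is invertible by Vandermonde's formula. A smooth field vanishing in $U$ has all its derivatives equal to zero at $x_0$. So, for small $h$, the fields $\F_h,\dots,\F_{h/d}$ are linearly independent on $U$.
\end{proof}

For lower hybrid waves, the assumption on $x_0$ also follows from the criterion of \S\ref{sub-lh}.

\begin{crllr}\label{cor-lh}
Assume Hypothesis~\ref{hyp-1} and the conditions of Proposition~\ref{pro-crit}. Suppose that $\cR\ne\emptyset$, that $\B$ has a vector potential in $\Omega$, and that $\omega$ lies outside the discrete set of eigenfrequencies. Then all the conclusions of Theorem~\ref{thm-lap} hold. Moreover, for every antenna datum $\ell$ outside a closed subspace of infinite codimension, the lossless problem has no solution in $\V$, and
\[
\lim_{j\to\infty}Q_j(\ell)=Q(\ell)>0
\]
for every absorbing sequence.
\end{crllr}
\begin{proof}
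Hypothesis~\ref{hyp-2} holds by Proposition~\ref{pro-crit} and Lemma~\ref{lem-escape}. The set $U$ is a component of $\{N<1/\varpi\}$, and $U\ne\Omega$. Its boundary therefore contains a component of the smooth closed surface $\{N=1/\varpi\}$, on which $S=1-\sigma/\varpi>0$. The flux of $\B$ through this component vanishes, so $\X\cdot\bb=0$ at one of its points $x_0$. The escape function $\X\cdot\xi$ is then zero on the fibre of $\Sigma$ over $x_0$, and Lemma~\ref{lem-escape} gives $x_0\notin Z$. Theorems~\ref{thm-lap} and~\ref{thm-heat} apply.
\end{proof}

\end{document}
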